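\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\HP}{\mathbb{H}\mathrm{P}}
\newcommand{\x}{\times}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\oH}{\overline{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\hur}{hur}
\numberwithin{equation}{section}

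\begin{document}

\title{Bordism and Positive Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C20; Secondary 55N22, 57R75}

\begin{abstract}
We prove that in dimensions $\geq2$ every oriented cobordism class, and every spin cobordism class with vanishing $\alpha$-invariant, contains a simply connected manifold of positive Ricci curvature. The main tool is a fiber sum which turns certain fiber bundles over an arbitrary base of small dimension into Ricci positive manifolds without changing their cobordism class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we prove
\begin{thm}\label{mt}
Let $n\geq2$.
\begin{enumerate}
\item Every class in $\Omega_n^{SO}$ contains a simply connected manifold of positive Ricci curvature.
\item A class in $\Omega_n^{Spin}$ contains such a manifold if and only if it lies in the kernel of $\alpha\colon\Omega_n^{Spin}\to ko_n$.
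\end{enumerate}
\end{thm}
Here simply connected includes connected. The condition in (2) is already necessary for positive scalar curvature \cite{hi1}.

For scalar curvature, these two statements are the bordism theoretic parts of the theorems of Gromov and Lawson \cite{gl} and Stolz \cite{st1}. Stolz obtains the second from $\HP^2$-bundles, and F\"uhring \cite{fu} obtains the first from $\CP^2$-bundles. Their method does not apply directly to Ricci curvature, because shrinking the fibers does not improve the curvature in the directions of the base. For instance, the kernel of $\alpha$ in dimension $9$ is generated by $S^1\x\HP^2$, which has no Ricci positive metric. There is also no general surgery lemma with which to connect components or kill fundamental groups.

The closest earlier results are the following. Reiser \cite{re} proved (1) modulo torsion and raised the spin case as an open problem. G.~H\"ohn and P.~H\"ohn \cite{hh} showed that Ricci positive manifolds span the kernel of the $\hat A$-genus in $\Omega_*^{Spin}\otimes\Q$, which Dessai \cite{de} had checked up to dimension $100$. These rational statements allow multiples and disjoint unions, and they do not see torsion.

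The handle cancellation argument of \cite{gl} turns Theorem \ref{mt} into
\begin{cor}
Every closed simply connected manifold of dimension $\geq5$ with positive scalar curvature is obtained from a simply connected Ricci positive manifold by surgeries of codimension $\geq3$.
\end{cor}

\begin{rem}
We do not decide whether such a manifold is itself Ricci positive. Theorem \ref{mt} shows that no invariant of oriented or spin cobordism can prevent this. We do not claim that our representatives are string, so the theorem has no bearing on Stolz's conjecture about the Witten genus \cite{st2}.
\end{rem}

The idea of the proof is to hide the base of a bundle $E\to Y$ inside a manifold which is already Ricci positive. We embed $Y$ into a Ricci positive manifold $Z$ and form the fiber sum of $E$ and $Z\x S^2$ along $Y$. Since $Z\x S^2$ bounds, the cobordism class is that of $E$. If $S^2$ and the fibers are very small, the curvature of $Z$ compensates for that of $Y$. It then remains to generate the cobordism rings by bundles whose bases are small enough for $Z$ to exist.

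Sec.~\ref{outline} gives an outline. Secs.~\ref{deform} and \ref{cores} contain the geometry. In Sec.~\ref{numbers} we compute characteristic numbers of some projective bundles. We treat $\Omega_*^{Spin}/\Tor$ in Sec.~\ref{free}, the torsion of $\Omega_*^{Spin}$ in Sec.~\ref{torsion}, and the oriented case in Sec.~\ref{oriented}.

\section{Outline of the proof}\label{outline}

The second fundamental form $\II$ of a boundary refers to the outward normal, so that Euclidean balls have $\II>0$. Spheres carry the unit round metric unless otherwise stated. A \emph{filling} of a closed connected Ricci positive manifold $L$ is a compact connected Ricci positive manifold whose boundary is isometrically identified with $L$ and has $\II>0$.

\begin{dfn}
Let $G$ be a compact Lie group. A \emph{$G$-core} is a closed $G$-manifold $P^d$ with a fixed point such that the complement $P^\circ$ of an open linear disk around this point has an invariant metric with $\Ric>0$ and $\II>0$, inducing the round metric on $S^{d-1}$. For trivial $G$ we speak of a \emph{core}.
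\end{dfn}

Cores were introduced by Burdick \cite{bu}, following Perelman \cite{pe}. We use these facts from \cite[Sec.~1, Theorems B and C]{re}.
\begin{itemize}
\item[(C1)] Cores are simply connected and carry Ricci positive metrics. Connected sums of cores are cores.
\item[(C2)] $S^d$ for $d\geq2$, $\CP^d$, $\HP^d$ and the Wu manifold $SU(3)/SO(3)$ are cores.
\item[(C3)] Complex projective bundles, and linear sphere bundles with fibers of dimension $\geq2$, over cores are cores.
\end{itemize}
We show that the classes in Theorem \ref{mt} contain cores.

A \emph{core bundle} is a bundle $E\to Y$ over a closed manifold with structure group $G$ and a $G$-core as fiber. The fixed point gives a section $Y\subset E$, whose normal bundle we call $V$. No assumption is made on the curvature or the fundamental group of $Y$. Our main geometric result is

\begin{thm}\label{sum}
Let $E^n\to Y^k$ be a core bundle and $Z^{n-2}$ a core. Let $Y\subset Z$ be an embedding of codimension $\geq3$ with normal bundle $\nu$. For every bundle isometry $\nu\oplus\R^2\cong V$, the corresponding fiber sum of $Z\x S^2$ and $E$ along $Y$ is a core.
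\end{thm}

\begin{cor}\label{stable}
Let $E$, $Z$ and $Y\subset Z$ be as above, with $n\geq2k+1$. Suppose that $TZ|_Y$ and $TE|_Y$ are stably isomorphic. If $E$ is oriented, it is oriented cobordant to a core. If $E$ and $Z$ are spin, $E$ is spin cobordant to a core.
\end{cor}
\begin{proof}
Composing the stable isomorphism with reflections and with a map $Y\to\RP^\infty\to SO$, we can give it any desired effect on orientations and spin structures. As $V$ has rank $>k$, it is realized by an isometry $\nu\oplus\R^2\cong V$. Attaching $D(V)\x[0,1]$ to a cylinder gives a cobordism between the fiber sum and $(Z\x S^2)\sqcup E$. Finally $Z\x S^2=\partial(Z\x D^3)$.
\end{proof}

Let $\cC\subset\Omega_*^{Spin}$ consist of the classes of cores of dimension $\geq4$. It is a graded subgroup by (C1), and it is closed under products by Proposition \ref{bundle} below. Let $\eta$ be the nonbounding circle and $K$ the K3 surface. Let $B$ be the Bott manifold, the $3$-connected almost parallelizable $8$-manifold with $\hat A(B)=1$. Recall that $\Omega_n^{Spin}=0$ for $n=3,5,6,7$, that $K$ generates $\Omega_4^{Spin}$, and that $B$ and $\HP^2$ generate $\Omega_8^{Spin}$. In particular $\cC$ is zero below dimension $8$.

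Let $\mathcal R$ be the unital subring generated by $\eta,K,B$. In Sec.~\ref{cores} we show that $\mathcal R\cdot\cC\subset\cC$. Hence $\cS:=\mathcal R+\cC$ is a subring in which $\cC$ is an ideal. In Secs.~\ref{free} and \ref{torsion} we prove

\begin{thm}\label{gen}
$\cS=\Omega_*^{Spin}$.
\end{thm}

This implies Theorem \ref{mt}\,(2). Indeed, $\alpha$ vanishes on $\cC$. Since
\[
ko_*=\Z[\eta,K,B]/(2\eta,\eta^3,\eta K,K^2-4B),
\]
the kernel of $\alpha$ on $\mathcal R$ is the ideal generated by $K^2-4B$, which is a multiple of $\HP^2$. So $\ker\alpha=\cC$.

\section{Deformations of Ricci positive metrics}\label{deform}

We use Perelman's gluing theorem \cite{pe}. If two Ricci positive manifolds have isometric compact boundary components with $\II_1+\II_2>0$, their union has a Ricci positive metric which is unchanged outside a small neighborhood of the seam. This also holds for smooth compact families; see \cite{bww,rw}. The proof interpolates by polynomials in the normal coordinate, so it respects actions of compact groups. All constructions of this section likewise preserve the compact symmetry groups of their data.

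The first lemma is a form of the neck constructions in \cite{pe,cn}.

\begin{lem}\label{neck}
Let $g_\tau$, $0\leq\tau\leq1$, be a smooth path of metrics of equal volume on a closed connected manifold $L^l$, with $\Ric(g_\tau)>(l-1)\mu^2$ for some $\mu>0$. Then $[0,1]\x L$ has a Ricci positive metric which induces $g_0$ with $\II>-2\mu$ at one end, and $R^2g_1$ with $\II>\mu/R$ at the other end, for some $R>0$.
\end{lem}
\begin{proof}
By Moser's argument we may assume, after an isotopy, that the volume forms agree. Choose $\mu'\in(\mu,2\mu)$ with $\Ric(g_\tau)>(l-1)\mu'^2$. For constants $A,\eps$ with $A\eps\leq1$ consider
\[
ds^2+\varphi(s)^2g_{\eps\log s},\qquad \varphi=\mu's^{1-A\eps^2},\qquad 1\leq s\leq e^{1/\eps}.
\]
Then $\mu'e^{-A\eps}\leq\varphi/s\leq\mu'$. The slices have shape operator $S=s^{-1}(1-A\eps^2+\frac\eps2g_\tau^{-1}\dot g_\tau)$, and $g_\tau^{-1}\dot g_\tau$ is trace free. The radial, mixed and tangential parts of the Ricci tensor therefore satisfy
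\begin{gather*}
-\operatorname{tr}S'-|S|^2\geq\eps^2(A-C)s^{-2},\qquad |\operatorname{div}S|\leq C\eps s^{-2},\\
\Ric(\varphi^2g_\tau)-S'-(\operatorname{tr}S)S\geq(c-C\eps)s^{-2}
\end{gather*}
for small $\eps$, where $c,C>0$ do not depend on $A,\eps$. Choose $A$ large, then $\eps$ small, and multiply the metric by $\mu'^{-2}$.
\end{proof}

Any path of Ricci positive metrics can be scaled to constant volume, and $\mu$ can be taken arbitrarily small. Also, a small conformal change turns $\II\geq0$ into $\II>0$ without changing the boundary metric. This gives

\begin{cor}\label{iso}
A compact connected Ricci positive manifold with $\II\geq0$, whose boundary metric is joined to $g$ by a path of Ricci positive metrics, can be made a filling of $g$.
\end{cor}

The next lemma creates curvature of size $1/\rho$ near a submanifold at almost no cost elsewhere.

\begin{lem}\label{conf}
Let $n\geq2$ and $\theta,C,\Lambda,\eps>0$. If $\rho_0$ is small and $\rho_1$ is small in terms of $\rho_0$, there is a smooth function $u\colon[0,\infty)\to[0,\eps]$ with
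\[
-\Lambda\leq u'\leq0,\qquad u'=-\Lambda\ \text{on}\ [0,\rho_1],\qquad u=0\ \text{on}\ [\rho_0,\infty)
\]
and the following property. Let $\rho$ be a positive function on a manifold $(M,g)$, $2\leq\dim M\leq n$, such that
\begin{equation}\label{dist}
|d\rho|\leq2,\qquad\Hess\rho\geq-C,\qquad\Delta\rho\geq\theta/\rho-C\qquad\text{on }\{\rho\leq\rho_0\}.
\end{equation}
Then $\Ric(e^{2u(\rho)}g)-\Ric(g)$ is $\geq-\eps g$ everywhere, and $\geq\frac{\theta|u'|}{2\rho}g$ on $\{\rho\leq\rho_1\}$. These two estimates persist if $u$ is multiplied by $\tau\in[0,1]$, or if $u'$ is multiplied by a nondecreasing cutoff function equal to $1$ beyond $\rho_1$.
\end{lem}
\begin{proof}
In dimension $n$ the difference equals
\begin{equation}\label{cf}
-(n-2)(\Hess u-du^2)-(\Delta u+(n-2)|du|^2)g.
\end{equation}
With $\chi=-u'\in[0,\Lambda]$, this is at least
\[
\chi\,(\theta/\rho-nC-4n\Lambda)+4n\min(\chi',0).
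\]
For small $\rho_0$ this is $\geq\theta\chi/2\rho$ wherever $\chi'\geq-\theta\chi/(16n\rho)$. Take $\chi$ nonincreasing, equal to $\Lambda$ on $[0,\rho_1]$, and satisfying this inequality, with equality beyond $2\rho_1$. As $\rho_1\to0$, both $\chi$ and $\chi'$ tend to zero on $[\rho_0/2,\rho_0]$. So $\chi$ can be cut off there with an error below $\eps$.
\end{proof}

\begin{lem}\label{thin}
Let $N\to(Y,g_Y)$ be a smooth bundle of compact connected manifolds with nonempty boundary over a closed manifold. Suppose it has fiber metrics $g_N$ with $\Ric>0$ and $\II>2\kappa>0$, and a horizontal distribution tangent to $\partial N$. For small $t$, $N$ has a Ricci positive metric which induces $g_Y+t^2g_N$ on $\partial N$ and satisfies
\[
\II(U+X,U+X)\geq\kappa t^{-1}|U|^2-Ct|X|^2
\]
for vertical $U$ and horizontal $X$. This is uniform for compact families of data.
\end{lem}
\begin{proof}
We use unit vectors of $g_Y+t^2g_N$ and the submersion formulas \cite[9.36]{be}. The vertical part of the Ricci tensor is $\geq c\,t^{-2}$, the mixed part is $O(t^{-1})$, and the horizontal part is $O(1)$. The corresponding parts of $\II$ are $>2\kappa t^{-1}$, $O(1)$ and $0$.

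Solve $\Delta\phi=-1$ on each fiber with $\phi=0$ on the boundary, and apply \eqref{cf} to $u=At^2\phi$. Since $\Delta u=-A+O(t^2)$, the horizontal Ricci curvature increases by $A+O(t^2)$. The vertical part changes by $O(1)$, while the mixed part and $\II$ change by $O(t)$. Choose $A$ large and then $t$ small.
\end{proof}

Call a compact $O(b)$-manifold, $b\geq2$, \emph{rotational} if the fixed set has codimension $b$ and its complement is equivariantly a product with $S^{b-1}$. An invariant metric has the form $g=\bar g+h^2g_{S^{b-1}}$ off the fixed set. Here $|dh|\to1$ as $h\to0$, and $h^{-1}\Hess_{\bar g}h$ is bounded, being part of the curvature tensor.

\begin{lem}\label{shrink}
Let finitely many rotational manifolds with invariant metrics be given, each with its own bound $\Ric>\kappa\geq0$. Let $\eps,\Lambda\in(0,1)$. For all small $\sigma$ there are smooth functions $\psi,u$ of $h$ such that:
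\begin{enumerate}
\item $\psi$ is concave, $\psi=h$ on $[0,\sigma]$, and $\psi'=\eps$ on $[2\sigma,\infty)$.
\item $0\leq u\leq\eps$, $-\Lambda\leq u'\leq0$, $u'(2\sigma)=-\Lambda$, and $u=0$ on $[\eps,\infty)$.
\item On each manifold $g'=e^{2u}(\bar g+\psi^2g_{S^{b-1}})$ is smooth. It is joined to $g$ by a path of invariant metrics, including both ends, with $\Ric>\kappa$ and volume at least $\min(\operatorname{vol}g,\operatorname{vol}g')$.
\end{enumerate}
\end{lem}
\begin{proof}
Take any $\psi$ as in (1) and put $\vartheta=h\psi'/\psi$. Then $\eps\leq\vartheta\leq1$, $1-\vartheta\leq2\sigma/(\eps h)$, and $\vartheta=1$ for $h\leq\sigma$. The horizontal and vertical Ricci curvatures of $g_\psi=\bar g+\psi^2g_{S^{b-1}}$ are
\begin{gather*}
\Ric(\bar g)-(b-1)\Big(\vartheta\frac{\Hess_{\bar g}h}{h}+\frac{\psi''}{\psi}dh^2\Big),\\
-\vartheta\frac{\Delta_{\bar g}h}{h}-\frac{\psi''}{\psi}|dh|^2+(b-2)\Big(\frac1{\psi^2}-\vartheta^2\frac{|dh|^2}{h^2}\Big).
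\end{gather*}
As $\psi''\leq0$ and $\psi\leq h$, they fall short of those of $g$ by at most $C(1-\vartheta)$.

In the metric $g_\psi$ the function $h$ satisfies \eqref{dist} with $\theta=\eps/2$, uniformly in $\sigma$. Take $u$ from Lemma \ref{conf} with sufficiently small error, and cut off $u'$ within $[0,\sigma]$ so that $u$ is constant near $0$. For small $\sigma$, the gain $\eps\Lambda/4h$ exceeds $C(1-\vartheta)$ on $\{\sigma\leq h\leq\rho_1\}$, and $C(1-\vartheta)$ is arbitrarily small on $\{h\geq\rho_1\}$. Hence $\Ric(g')>\kappa$.

The same estimates apply along the path which first passes through $e^{2\tau u}g$ and then changes the warping function linearly from $h$ to $\psi$. The volume increases on the first part and decreases on the second.
\end{proof}

\begin{rem}\label{hyp}
Consider an invariant hypersurface. Passing from $g$ to $g_\psi$ multiplies its principal curvatures along the orbits by $\vartheta\in[\eps,1]$ and leaves the others unchanged. Passing on to $g'$ adds a number of absolute value $\leq2\Lambda$ to all of them and multiplies them by $e^{-u}$.
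\end{rem}

We come to the main construction. When $Y$ is a point it is close to the surgery of Sha and Yang \cite{sy} and to the blow-ups of Hupp, Naber and Wang \cite{hnw}. We need it for an arbitrary submanifold.

\begin{prop}\label{insert}
Let $(Z,g)$ be compact and Ricci positive, and let $m\geq2$. Let $Y$ be a closed submanifold of the interior with normal bundle $\nu$ of rank $c\geq3$, and let $\mathcal U$ be a neighborhood of $Y$. Let $N\to Y$ be a smooth bundle of fillings of $S(\nu_y)\x S^m$, $y\in Y$. For all small $\delta$, the manifold
\[
(Z\setminus\operatorname{int}D(\nu))\x S^m\ \cup\ N
\]
has a Ricci positive metric equal to $g+\delta^2g_{S^m}$ on $(Z\setminus\mathcal U)\x S^m$.
\end{prop}
\begin{proof}
For a metric $\gamma$ and a positive function $f$ put $\Ric^f(\gamma)=\Ric(\gamma)-mf^{-1}\Hess f$. This is the horizontal Ricci curvature of $\gamma+\delta^2f^2g_{S^m}$ for every $\delta$.

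\emph{Step 1: A model for the normal spaces.} On $\R^c\setminus0$ put
\[
\lambda=\frac{c-2}{m},\quad C_0=(c-2)(1+\lambda),\quad w=1+r^{-1/2},\quad v=\frac{\log w}{C_0},\quad f=e^{-\lambda v}.
\]
By \eqref{cf} and the choice of $\lambda$, the Hessians of $v$ cancel. With Euclidean derivatives we get
\[
\Ric^f(e^{2v}g_{\R^c})=-(\Delta v)g_{\R^c}-C_0\,dv^2\geq-\frac{\Delta w}{C_0w}\,g_{\R^c}=\frac{(2c-5)r^{-5/2}}{4C_0w}\,g_{\R^c}>0.
\]
For $r\leq1$ the eigenvalues relative to $e^{2v}g_{\R^c}$ are at least $(8C_0)^{-1}(e^vr)^{-2}$.

Fix a smooth function $\omega_0$ with $0\leq\omega_0'\leq1$, $\omega_0=0$ on $[0,\infty)$ and $\omega_0'=1$ on $(-\infty,-1]$. For small $\eps_0>0$ let
\[
\omega=\exp(\eps_0\,\omega_0(\log r)),\qquad a=\omega e^vr,\qquad\gamma=e^{2v}dr^2+a^2g_{S^{c-1}}.
\]
The factor $\omega\leq1$ increases the term $(c-2)/a^2$ in the Ricci curvature. It changes the other terms by $O(\eps_0)(e^vr)^{-2}$, and only where $r\leq1$. So we can fix $\eps_0$ with $\Ric^f(\gamma)>0$. Note that $\omega\to0$ as $r\to0$.

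Let $s=\int_0^re^v\,dr$. From $0\leq-rv'\leq1/(2C_0)$ we obtain $e^vr\leq s\leq2e^vr$ and
\begin{equation}\label{model}
a\leq\omega s,\qquad\frac1{2s}\leq\frac{a_s}{a}\leq\frac4s,\qquad0\leq\frac{f_s}{f}\leq\frac1s,\qquad\frac{f_{ss}}{f}=O(s^{-2}).
\end{equation}
Moreover $r\,\partial_r\log(a/f)\geq1/2$, so $a/f$ increases from $0$. Now replace $r$ by $r/\xi$ in $v,f,\omega$. This is a homothety, so all these statements persist. As $\xi\to0$, the pair $(\gamma,f)$ converges smoothly to $(g_{\R^c},1)$ away from $0$.

\emph{Step 2: Placing the model in $Z$.} Identify a tube around $Y$ with a disk bundle in $\nu$ by the exponential map, and let $r$ be the distance from $Y$. Using the normal connection, take the metric $g_Y+\gamma$ and the function $f$ on $\{r\leq r_1\}$. Take $g$ and the function $1$ on $\{r\geq2r_1\}$. Interpolate by a fixed cutoff function of $r/r_1$, and call the result $(\hat g,f)$. Let $s$ be the radial $\hat g$-distance from $Y$, which is a function of $r$. We claim that
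\begin{equation}\label{err}
\Ric^f(\hat g)\geq-C/s,\qquad\Hess s\geq-C,\qquad\Delta s\geq1/s-C
\end{equation}
near $Y$, with $C$ independent of $r_1$, provided $\xi$ is small in terms of $r_1$.

On $\{r\leq r_1\}$ we have a submersion with totally geodesic fibers, and the Killing fields of $O(c)$ have bounded length. So the Ricci tensor differs from that of the fiber by $O(1)$ \cite[9.36, 9.59]{be}, and \eqref{err} follows from Step 1. On the annulus $\{r_1\leq r\leq2r_1\}$ it suffices to consider the limit $\xi=0$. The smooth metrics $g$ and $g_Y+g_{\R^c}$ agree along $Y$, and $r$ is the distance function for both. Their interpolation therefore has bounded first derivatives and curvature $O(1/r_1)$. Here and further out, $r\Hess r$ is the projection onto the normal spheres up to $O(r)$. This proves the claim.

Now consider $\hat g+\delta^2f^2g_{S^m}$, and discard the inner tube where $a<\delta f$. On the remaining part $\delta f/s$ tends to zero uniformly with $\delta$: near $Y$ it is $\leq\omega$, and elsewhere $f/s$ is bounded. By \eqref{model}, the Ricci curvature along $S^m$ is $(m-1)(\delta f)^{-2}-O(s^{-2})$, which is large and positive. Apply Lemma \ref{conf} with $\rho=s$, $\theta=1$, $\rho_1=3r_1$ and a fixed $\Lambda>2C$. The error in that lemma is taken below the least Ricci curvature of $g$. The parameters are chosen in the order $\Lambda,\rho_0,r_1,\xi,\delta$. The resulting metric is Ricci positive.

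\emph{Step 3: Gluing.} On the new boundary $a=\delta f=:t$. Up to the constant conformal factor, its metric is $g_Y+t^2(g_{S^{c-1}}+g_{S^m})$. Before the conformal change, $\II$ has no horizontal or mixed part. After it, \eqref{model} gives
\[
\II(U+X,U+X)\geq-4\omega t^{-1}|U|^2+\Lambda|X|^2.
\]
Both $t$ and the boundary value of $\omega$ tend to zero with $\delta$. So for small $\delta$ we can glue in $N$ with the metric of Lemma \ref{thin}.
\end{proof}

\section{Cores and fiber bundles}\label{cores}

\begin{lem}\label{close}
Let $a\geq3$ and $b\geq2$. Let $N$ be a $G$-invariant filling of $S^{a-1}\x S^b$, where $G$ acts on the boundary through $O(a)\x O(b)$. Then $N\cup(D^a\x S^b)$ is a $G$-core.
\end{lem}
\begin{proof}
For $e\geq1$ consider the metric $dt^2+\cos^2t\,g_{S^e}+\psi(t)^2g_{S^{a-1}}$, $0\leq t\leq\pi/2$, on $S^{a+e}$. Here $\psi$ is concave, equal to $\sin t$ near $0$, and even at $\pi/2$. The Ricci eigenvalues
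\[
e-(a-1)\frac{\psi''}{\psi},\qquad e+(a-1)\frac{\psi'}{\psi}\tan t,\qquad-\frac{\psi''}{\psi}+(a-2)\frac{1-\psi'^2}{\psi^2}+e\frac{\psi'}{\psi}\tan t
\]
are positive. Take $e=b$, and $\psi=\delta$ on $[\pi/4,\pi/2]$. Let $x_0$ be the coordinate of $S^b$ fixed by $O(b)$. The disk $\{x_0\geq0\}$ has totally geodesic boundary. The boundary metric is of the same type with $e=b-1$, and linear interpolation from $\psi$ to $\sin t$ joins it to the round metric.

For $t>\pi/4$ our metric is the product of an open set of $S^{b+1}$ with $\delta^2g_{S^{a-1}}$. Choose an $O(b)$-fixed point of this open set with $x_0>0$, and insert $N$ there by Proposition \ref{insert}. The complement of the removed tube in $S^{a+b}$ is equivariantly $D^a\x S^b$, and $\{x_0\leq0\}$ is a linear disk in it. Apply Corollary \ref{iso}.
\end{proof}

\begin{cor}\label{incore}
In Proposition \ref{insert} let $Z$ be a core and $m=2$. Then the resulting manifold is a core.
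\end{cor}
\begin{proof}
Move $Y$ into the interior of $Z^\circ$ and apply the proposition to $Z^\circ$. By Corollary \ref{iso} we obtain a filling of $\partial Z^\circ\x S^2$. Now use Lemma \ref{close}.
\end{proof}

The following is an equivariant counterpart of \cite[Theorem A]{re}.

\begin{prop}\label{bundle}
Let $P_1^a$ be a $G$-core and $P_2^b$ an $H$-core, with $a\geq3$ and $b\geq2$. Let $Q\to P_1$ be a $G$-equivariant principal $H$-bundle. Then $Q\x_HP_2$ is a $G$-core. In particular $P_1\x P_2$ is a $G\x H$-core.
\end{prop}
\begin{proof}
Lemma \ref{close}, applied to $P_1^\circ\x S^b$, makes $P_1\x S^b$ a $G\x O(b)$-core. By construction, the metric on $P_1^\circ\x S^b$ is conformal to a product outside a collar. The manifold $(P_1\x S^b)^\circ$ is rotational, and one component $F\cong P_1$ of its fixed set lies in the interior. Apply Lemma \ref{shrink} to this manifold and its boundary, with a fixed $\kappa>0$. We choose $\eps$, then $\Lambda$, then $\sigma$ small. By Remark \ref{hyp} the boundary still has $\II>0$.

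Let $H$ act on $S^b$ through its representation at the fixed point of $P_2$. Choose an invariant connection on $Q$ which is trivial over the disk around the fixed point of $P_1$ and over the collar. In the formula for $g'$, read $g_{S^{b-1}}$ as the vertical metric defined by this connection. We obtain a metric on $(Q\x_HS^b)^\circ$. Let $\Omega$ be the curvature form. By \cite[9.36]{be} the Ricci tensor changes by terms of size
\[
\psi^2|\Omega|^2,\qquad\psi|\operatorname{div}\Omega|,\qquad\psi|\Omega(\nabla u,\cdot)|,\qquad\psi\vartheta|\Omega(\nabla\log h,\cdot)|.
\]
The unbounded part of $\nabla\log h$ is tangent to $S^b$ and is annihilated by $\Omega$. So all these terms are $O(\max\psi)=O(\eps+\sigma)$, and the metric is Ricci positive.

Remove the component of $\{h<2\sigma\}$ containing $F$, and put $t=\psi(2\sigma)$. Up to a constant factor, the new boundary is a bundle of round spheres of radius $t$ over $F$. Its base metric and connection converge as $\sigma\to0$. The horizontal part of its second fundamental form is $\Lambda+O(\sigma)$, the mixed part is $O(t)$, and the vertical part is $\geq-2\eps/t$. Hence we can glue in $Q\x_HP_2^\circ$ with the metric of Lemma \ref{thin}. The result is $(Q\x_HP_2)^\circ$. Lemma \ref{shrink}\,(3) and Corollary \ref{iso} make its boundary round.
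\end{proof}

Clearly $S^d$ is an $O(d)$-core. For $d\geq2$, $\CP^d$ is a $U(d)\rtimes\Z_2$-core, where $\Z_2$ acts by conjugation. To see this, give the disk bundle $(\CP^d)^\circ\to\CP^{d-1}$ a connection metric with small hemispheres as fibers. It is Ricci positive, and its totally geodesic boundary is a Berger sphere. The canonical variation joins this to the round sphere through Ricci positive metrics \cite[9.70]{be}, so Corollary \ref{iso} applies.

Next we need a variant of Perelman's ambient space for connected sums \cite{pe}.

\begin{lem}\label{socket}
Let $c\geq3$ and $\kappa>0$. The complement of a ball around an $O(c)$-fixed point in $D^c\x S^2$ has an invariant Ricci positive metric with the following boundary. The outer component is $S^{c-1}\x S^2$ with $\II>0$. The inner component is a round sphere of some radius $t$ with $\II>-\kappa/t$.
\end{lem}
\begin{proof}
Let $D^c$ be a hemisphere. Apply Lemma \ref{conf} with $\Lambda=1$ to the distance from the fixed point. Remove the ball of small radius $r$, and scale so that the conformal factor is $1$ on its boundary $L$. Then $L$ is nearly round, with sectional curvature $r^{-2}+O(1)$. Its principal curvatures, with respect to the normal pointing out of the ball, are $r^{-1}-1+O(r)$. With $\mu=r^{-1}-\frac12$ and $l=c+1$ we thus have $\Ric(L)>(l-1)\mu^2$, and the principal curvatures lie in $(0,\mu)$.

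Apply Lemma \ref{shrink} to the complement of the ball and to $L$, with small $\Lambda$. By Remark \ref{hyp}, the new inner boundary $L'$ has $\II>-\mu$. Its volume is arbitrarily small if $\eps$ and $\sigma$ are. Join the round metric to $L$ by a fixed Ricci positive path, and continue to $L'$ by the path of Lemma \ref{shrink}. Scale all these metrics down to the volume of $L'$. They then all satisfy $\Ric>(l-1)\mu^2$.

Now attach the cylinder of Lemma \ref{neck}, after scaling the outer piece by $R$. The inner boundary becomes round with $\II>-2\mu$, and its radius is as small as we wish. The outer boundary is a totally geodesic product of round spheres, which we adjust as in Corollary \ref{iso}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sum}]
Let $P$ be the fiber of $E$, and let $\kappa$ be the least principal curvature of $\partial P^\circ$. Associate the manifold of Lemma \ref{socket} to the frame bundle of $\nu$. Glue it fiberwise to the bundle with fiber $P^\circ$, scaled by $t$, using the given isometry $S(\nu\oplus\R^2)\cong S(V)$. We get a bundle of fillings $(D(\nu_y)\x S^2)\#P$ of $S(\nu_y)\x S^2$. Inserting it into $Z\x S^2$ gives the fiber sum, which is a core by Corollary \ref{incore}.
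\end{proof}

It remains to find $Z$. In the spin case this can be done for every base of small dimension.

\begin{prop}\label{small}
Let $E^n\to Y^k$ be a core bundle with spin total space and fibers of dimension $\geq8$. If $k\leq5$ or $n\geq5k-6$, then $[E]\in\cC$.
\end{prop}
\begin{proof}
We construct $Z$ as in Corollary \ref{stable}. The space $BSpin$ has a cell structure with finite skeleta whose $5$-skeleton is $S^4$. So $TE|_Y$ is stably induced by a map $f\colon Y\to T$ from a spin bundle $\zeta$ of rank $\dim T\leq k$, where $T$ is the $k$-skeleton. For $k\leq3$ take $Z=S^{n-2}$. For $k=4,5$ take $Z=S(\zeta\oplus\R^{n-9})$ over $S^4$, and embed $Y$ by general position.

Let $k\geq6$. Embed $Y$ into $Z_0=S^{2k}$ and extend $f$ to a map from $Z_0$ to the cone $CT$. Suppose inductively that $Y$ lies in a stably parallelizable core $Z_i$, and that $f$ extends to a map $Z_i\to T\cup C(T^{(j)})$. Make this map transverse to the centers of the $(j+1)$-cells outside $T$. Their preimage $W$ is a closed submanifold of codimension $j+1$, disjoint from $Y$. Put
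\[
Z_{i+1}=\partial\big((Z_i\setminus\text{open tube around }W)\x D^3\big).
\]
This is a core, by Corollary \ref{incore} with the filling $S^j\x D^3$. It is stably parallelizable and contains $Y$. It projects to $Z_i\setminus W$, so $f$ extends to a map $Z_{i+1}\to T\cup C(T^{(j-1)})$.

This step is needed for $j=k,k-1,\dots,6$ and $j=4$. We end with a stably parallelizable core of dimension $2k+2(k-4)$, over which $f^*\zeta$ extends to a spin bundle $\zeta'$ of rank $k$. Take $Z=S(\zeta'\oplus\R^{n-5k+7})$. It has dimension $n-2$, is a core by (C3), and contains $Y$ via a section.
\end{proof}

\begin{cor}\label{module}
$\mathcal R\cdot\cC\subset\cC$.
\end{cor}
\begin{proof}
Let $P$ be a spin core of dimension $d\geq8$. Proposition \ref{small} applies to $\eta\x P$ and $K\x P$.

The bundle $TB$ is stably induced, by a map of degree one, from $240$ times a generator of $\pi_8(BO)$. The image of $\pi_8(BSO(6))$ has index $4$, so this class is represented by a bundle $\zeta$ of rank $6$. Let $Z=S(\zeta\oplus\R^{d-7})$, a core of dimension $d+6\geq14$, and lift the map to $B\to Z$ by a section. By Haefliger's theorem \cite{ha}, a $(2k-z+1)$-connected map from a closed $k$-manifold to a $z$-manifold is homotopic to an embedding if $2z\geq3k+3$. As $B$ and $Z$ are $3$-connected, this applies. The bundle $\nu\oplus\R^2$ is stably trivial of rank $\geq8$ with zero Euler class, hence trivial. Since $B$ has only one spin structure, Theorem \ref{sum} gives a core which is spin cobordant to $B\x P$.
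\end{proof}

\section{The characteristic numbers of some projective bundles}\label{numbers}

We write $s_I(w)$, $s_I(c)$, $s_I(p)$ for the monomial symmetric functions in the Stiefel--Whitney, Chern and Pontrjagin roots.

Let $j$ be a positive integer which is not a power of $2$. Then $\binom{j-1}{i}$ is even for some $i$ with $1\leq i\leq j-2$. Fix such an $i$ and put $q=2j-2i\geq4$. Let $H$ and $H'$ be the hyperplane bundles of $\CP^{2i}$ and $\CP^1$. Define
\begin{align*}
M_j&=P(H\oplus\C\oplus\C^{q-2})\to\CP^{2i},\\
X_j&=P(H\oplus H'\oplus\C^{q-2})\to\CP^{2i}\x\CP^1,\\
P_j&=P(H\oplus H'^{\otimes2}\oplus\C^{q-2})\to\CP^{2i}\x\CP^1.
\end{align*}
Their real dimensions are $4j-2$, $4j$, $4j$. Let $O(2)=S^1\rtimes\Z_2$ act on $M_j$ and on $P_j$ as follows: $S^1$ multiplies one trivial summand, and $\Z_2$ is complex conjugation. Another trivial summand gives an invariant section. By Proposition \ref{bundle}, $M_j$ and $P_j$ are $O(2)$-cores. If $\lambda$ is the standard representation of $O(2)$, the representations at the fixed points are
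\begin{equation}\label{rep}
\lambda+(2j-2)(1+\det\lambda)\ \text{ for }M_j,\qquad\lambda+(2j-1)(1+\det\lambda)\ \text{ for }P_j.
\end{equation}
The manifolds $X_j$ and $P_j$ are the $M_j$-bundles over $S^2$ associated to the circle bundles of degree $1$ and $2$. Hence $[P_j]=2[X_j]$ in $\Omega_*^{SO}$.

\begin{lem}\label{odd}
$M_j$ and $P_j$ are spin. The numbers $s_{2j-1}(c)[M_j]$ and $s_{2j}(c)[X_j]=s_j(p)[X_j]$ are odd.
\end{lem}
\begin{proof}
Let $x=c_1(H)$ and $y=c_1(H')$, and let $z$ be the hyperplane class of the fiber. Since $c_1(M_j)=(2i+2)x+qz$, we find that $M_j$ and $P_j$ are spin and that $w_2(X_j)=y$.

On $M_j$ we have $z^{q-1}(z+x)=0$. So all monomials $x^az^{2j-1-a}$ with $a\leq2i$ evaluate to $\pm1$. Modulo $2$,
\begin{align*}
s_{2j-1}(c)[M_j]&=\langle(z+x)^{2j-1}+(q-1)z^{2j-1},[M_j]\rangle\\
&\equiv\sum_{a\leq2i}\binom{2j-1}{a}+1\equiv\binom{2j-2}{2i}+1\equiv1.
\end{align*}
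On $X_j$, Wu's formula gives $s_{2j}(c)\equiv Sq^2s_{2j-1}(c)=y\,s_{2j-1}(c)$, and $y$ is dual to $M_j$.
\end{proof}

\begin{lem}\label{real}
Let $X$ be $M_j$ or $X_j$, of complex dimension $l$. Let $m\geq1$ be a power of $2$ dividing $l$, and put $n=2l+m$. Let $\Z_2$ act on $X$ by conjugation and on $S^m$ antipodally. Then $s_n(w)[X\x_{\Z_2}S^m]=1$.
\end{lem}
\begin{proof}
$TX$ is stably a sum of line bundles with conjugation. Each gives a real plane bundle on $X\x_{\Z_2}S^m$ with $w=1+t+h$. Here $t$ generates $H^1(\RP^m;\Z_2)$, and $h$ restricts to the Chern class on $X$. Since $n/m$ is odd, $s_{n/m}(w)\equiv th^{l/m}$ modulo $t^2$ for this plane bundle. Raising to the $m$-th power gives $s_n(w)=t^mh^l$. Summing over the line bundles, we get $s_l(c)[X]$ modulo $2$.
\end{proof}

We record one more observation. Let $E\to Y$ be a core bundle with spin fiber. Since the fiber is simply connected, $w_1(E)$ and $w_2(E)$ are pulled back from $Y$, and $H^1(E;\Z_2)=H^1(Y;\Z_2)$. So spin structures on $E$ correspond to spin structures on $TY\oplus V$.

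\section{The spin cobordism ring modulo torsion}\label{free}

\begin{prop}\label{tfree}
$\cS\to\Omega_*^{Spin}/\Tor$ is surjective.
\end{prop}

We work in $\Omega_*^{SO}\otimes\Q$. Complete the sequence $X_j$ by putting $X_1=K/2$, and $X_j=\HP^j$ for $j=2,4,8,\dots$. The next lemma is modeled on Stong's description of $\Omega_*^{Spin}/\Tor$ in \cite{sg}.

\begin{lem}\label{mono}
The image of $\cS$ contains every monomial in the $X_j$ of dimension $0$ mod $8$, and twice every monomial of dimension $4$ mod $8$.
\end{lem}
\begin{proof}
We need $X_j$ for even $j$, and $2X_j$ and $X_iX_j$ for odd $i,j$. The manifolds $\HP^j$ and $P_j$ are spin cores, and $K\in\cS$. Also $X_1^2$ is an integral combination of $B$ and $\HP^2$, since it has $\hat A=1$ and signature $64$.

In the three remaining cases we exhibit a core bundle with spin total space over a base of dimension $\leq4$. Up to orientation it has the required rational class, and Proposition \ref{small} applies. Below, $L,L_1,L_2$ are the canonical real line bundles, and we use \eqref{rep}.

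\emph{$X_j$ for even $j$, not a power of $2$.} Take the $M_j$-bundle over $Y=\RP^2$ with $\lambda=T\RP^2$. Stably $TY\oplus V=(2j+4)L$, which is spin. The double cover of the total space is $P_j$.

\emph{$X_iX_j$ for odd $i,j\geq3$.} Let $Y=\RP^2\x\RP^2$, with $TY=T_1\oplus T_2$. Take the $M_i\x M_j$-bundle associated to the plane bundles $T_1\otimes L_2$ and $T_2\otimes L_1$. Stably
\[
TY\oplus V=2iL_1+2jL_2+6L_1\otimes L_2.
\]
With $t_a=w_1(L_a)$, this has $w_1=0$ and $w_2=t_1^2+t_2^2+(t_1+t_2)^2=0$. The total space has the fourfold cover $P_i\x P_j$.

\emph{$X_1X_j$ for odd $j\geq3$.} Hitchin \cite{hi2} constructed a free action of $\Z_2\x\Z_2$ on $K$. Let $Y$ be the quotient, an oriented manifold. As $K$ is simply connected and spin, $w_2(Y)$ is a quadratic form in $t_1,t_2$. The three double covers of $Y$ have signature $-8$, so they are not spin by Rokhlin's theorem. Hence $w_2(Y)=t_1^2+t_1t_2+t_2^2$. Take the $P_j$-bundle with $\lambda=L_1\oplus L_2$. Since $2j-1\equiv1$ mod $4$, we get $w_1(V)=0$ and $w_2(V)=w_2(Y)$. The total space has the fourfold cover $K\x P_j$.
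\end{proof}

For a partition $J$ and a spin manifold $M^n$, let $\sigma_J(M)\in KO_n$ be the characteristic number of $s_J$ in the $KO$-Pontrjagin classes \cite{abp}. For $n=4i$ we regard it as the corresponding twisted $\hat A$-number. This is an integer, and it is even if $i$ is odd. It vanishes for $|J|>i$, and equals $s_J(p)[M]$ for $|J|=i$. With $b^J=\prod_{j\in J}b_j$, the map
\[
\Phi\colon\Omega_*^{SO}\otimes\Q\to\Q[b_1,b_2,\dots],\qquad\Phi(M)=\sum_J\sigma_J(M)b^J,
\]
is a ring homomorphism. By Lemma \ref{mono}, each $\Phi(X_j)$ has integer coefficients.

Give $b_j$ the weight $j$. Call a monomial the \emph{leading term} of a polynomial mod $2$ if it occurs in it and every other monomial occurring has smaller weight, or equal weight and more factors. Leading terms multiply, and polynomials with distinct leading terms are linearly independent.

\begin{proof}[Proof of Proposition \ref{tfree}]
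\emph{The prime $2$.} We have $\Phi(X_1)=1-24b_1\equiv1$. If $j$ is not a power of $2$, then $\Phi(X_j)$ has the leading term $b_j$ by Lemma \ref{odd}. For $j=2,4,8,\dots$ the total Pontrjagin class of $\HP^j$ is $(1+u^2)^{j+1}$ mod $2$, where $u$ generates $H^4$. So the leading term is $b_{j/2}^2$.

Thus the monomials in the $X_j$ of dimension $4i$ have distinct leading terms. Their number is the rank of $\Omega_{4i}^{Spin}$. The map $\Phi$ for even $i$, and $\Phi/2$ for odd $i$, is integral on $\Omega_{4i}^{Spin}$. Hence the elements of Lemma \ref{mono} form a basis of $(\Omega_{4i}^{Spin}/\Tor)\otimes\Z_2$.

\emph{An odd prime $p$.} The ring $\Omega_*^{Spin}\otimes\Z_{(p)}=\Omega_*^{SO}\otimes\Z_{(p)}$ is polynomial. A class of dimension $4j$ is a generator if its Pontrjagin number $s_j$ has $p$-adic valuation $1$ when $N=2j+1$ is a power of $p$, and valuation $0$ otherwise \cite{sg}. The values $s_1(K)=-48$ and $s_j(\HP^j)=2j+2-4^j$ settle $j=1,2$.

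Let $j\geq3$. For odd $a$ with $3\leq a\leq j$, consider the hypersurface $\sum_{i=0}^ax_i^2y_i=0$ in $\CP^a\x\CP^{N-a}$. It is spin, it is a core by (C3), and it has $s_j=-2^a\binom Na$. Let $r$ be the remainder of $N$ mod $p$. We find a generator as follows.
\begin{itemize}
\item If $r\geq3$ or $N=p$, take $a=3$.
\item If $N=p^e$ with $e\geq2$, take $a=p^{e-1}$.
\item If $N=p^e+2$, take $\HP^j$, which has $s_j\equiv3-4$ mod $p$.
\item Otherwise $N-r$ is a positive multiple of $p$, but not a power of $p$. Let $a$ be the largest power of $p$ dividing it. Then $3\leq a\leq j$, and $p\nmid\binom Na$ by Lucas's theorem.\qedhere
\end{itemize}
\end{proof}

\section{The torsion of the spin cobordism ring}\label{torsion}

Homology now has $\Z_2$-coefficients. There is no odd torsion in $\Omega_*^{Spin}$. By \cite{abp}, $MSpin$ splits at $2$ into suspensions of $H\Z_2$ and one connective cover of $ko$ for each partition $J$ without parts equal to $1$. The cover begins in dimension $4|J|$ if $|J|$ is even, and in dimension $4|J|-2$ if $|J|$ is odd. So the torsion is the direct sum of three parts:
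\begin{itemize}
\item the multiples of $\eta$;
\item the homotopy groups $\mathcal E$ of the $H\Z_2$-summands;
\item the bottom groups $\Z_2$ of the covers with odd $|J|$.
\end{itemize}
The splitting also shows that every primitive of the comodule $H_*(MSpin)$ is spherical. Moreover, the kernel of the Hurewicz map on the torsion is $\eta\,\Omega_*^{Spin}$.

We use the following description from \cite{gp} and \cite[Secs.~4, 5]{st1}. The comodule algebra $H_*(MSpin)$ contains $H_*(ko)$, whose generators have degrees $4$, $6$ and $2^i-1$, $i\geq3$. The quotient $\oH=\Z_2\otimes_{H_*(ko)}H_*(MSpin)$ is polynomial, with one generator in each degree $n\geq8$, $n\neq2^i\pm1$. Furthermore
\begin{equation}\label{ext}
H_*(MSpin)\cong A_*\,\square_{A(1)_*}\,\oH,
\end{equation}
where $A(1)$ is the subalgebra of the Steenrod algebra $A$ generated by $Sq^1$ and $Sq^2$.

Let $A(1)$ act on homology by lowering degrees, and let $\Theta=Sq^2Sq^2Sq^2$ be its top element. By \eqref{ext}, the map $\hur\colon\Omega_*^{Spin}\to\oH$ has the same kernel as the Hurewicz map. Its image consists of all elements annihilated by $Sq^1$ and $Sq^2$. Since $H_*(H\Z_2)$ is free over $A(1)$, we have $\hur(\mathcal E)\subset\Theta\oH$.

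Let $E_0\to Y_0$ be a core bundle with spin fiber, and let $\tau$ be its tangent bundle along the fiber. Then $V-\tau$ is spin. As in \cite{st1,fu}, the fiberwise Pontrjagin--Thom construction gives a stable map
\[
t\colon\Th(V)\to\Th(V-\tau)\to MSpin.
\]
An element of $\pi_*(MSpin\wedge\Th(V))$ is represented by a map $Y\to Y_0$ with a spin structure on $TY\oplus V$. The $MSpin$-module map induced by $t$ sends it to the total space of the pullback bundle. If $z$ is the top homology class of $\Th(V)$, we put $x(E_0)=t_*z\in\oH$. This is multiplicative in $E_0$. A class $\gamma\in H^*(BSpin)$ evaluates on $t_*z$ to $\langle\gamma(V-\tau),[E_0]\rangle$.

\begin{lem}\label{generators}
$\oH$ has polynomial generators $x_n=x(E_n)$, where $E_n$ is a core bundle with spin fiber of dimension $\geq8$. The dimension $\beta_n$ of its base satisfies $5\beta_n-n\leq0$, except that $5\beta_n-n=2,6,2$ for $n=13,14,28$.
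\end{lem}
\begin{proof}
It suffices that some primitive class of $H^n(BSpin)$ evaluates nontrivially. Let $e(n)$ be the number of ones in the binary expansion of $n$. In $H^*(BSpin)$ we have $s_1=s_3=0$. Since $s_{2l}=s_l^2$ and $s_{2^{a+1}+1}=Sq^{2^a}s_{2^a+1}$ for $a\geq1$, we get $s_l=0$ whenever $e(l)\leq2$.

If $e(n)=1$, write $n=4k$. Then $s_k=0$ and $s_{k,k}=w_2^k=0$, so $s_{k,k,k,k}$ is primitive. It evaluates to $\binom{4k+4}{4}\equiv1$ on $E_n=\HP^k$, and $\beta_n=0$.

If $e(n)=2$, write $n=2l$. Then $s_{l,l}$ is primitive, and it equals $s_l(c)$ mod $2$ on complex bundles. By Lemma \ref{odd} we can take $M_j$ over a point if $l=2j-1$, and $X_j$ over $\CP^1$ if $l=2j$.

If $e(n)\geq3$, let $m$ be the largest power of $2$ dividing $n$, and write $n=2l+m$. We use $s_n$ and Lemma \ref{real}. If $l=2j-1$, then $m=1$, and we take $M_j\x_{\Z_2}S^1$ over $\RP^1$. If $l=2j$, we take $X_j\x_{\Z_2}S^m$. This is an $M_j$-bundle with structure group $O(2)$ over $\CP^1\x_{\Z_2}S^m$, so $\beta_n=m+2$.

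In all cases $j$ is not a power of $2$, because of the value of $e(n)$ and the conditions $n\geq8$, $n\neq2^i\pm1$. The number $5\beta_n-n$ can be positive only in the last case. There it equals $10-m(n/m-5)$, which is positive only for $n=13,14,28$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
We show $\cS_n=\Omega_n^{Spin}$ by induction on $n$. By Proposition \ref{tfree} only the torsion remains. The multiples of $\eta$ lie in $\cS$ by induction.

\emph{The Eilenberg--MacLane summands.} We claim that every element of $\Theta\oH$ of degree $n$ is the image of a torsion class in $\cC$, and we include this claim in the induction. It implies $\mathcal E_n\subset\cC+\eta\,\Omega_{n-1}^{Spin}\subset\cS$. Let $x$ be a monomial of degree $n+6$ in the generators of Lemma \ref{generators}, with $\Theta x\neq0$.

Suppose first that $x=x_i^4y$. The class $x_i^4$ is annihilated by $Sq^1$ and $Sq^2$, so $\Theta x=x_i^4\,\Theta y$. Both factors have positive degree. The first is the image of a spin class of dimension $<n$, which lies in $\cS$. The second is the image of a torsion class in $\cC$, by induction. The product of these classes is a torsion class in $\cC$.

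So assume that $x=x_{n_1}\cdots x_{n_r}$, with no generator occurring more than three times. Then $x=t_*z$ for the bundle $E_{n_1}\x\dots\x E_{n_r}$, which is a core bundle by Proposition \ref{bundle}. By \eqref{ext},
\[
H_*(MSpin\wedge\Th(V))\cong A_*\,\square_{A(1)_*}\big(\oH\otimes H_*(\Th(V))\big).
\]
Since $\Theta z\neq0$, the element $1\otimes z$ generates a free $A(1)$-module. This is a direct summand, as free $A(1)$-modules are injective. It gives a summand $\Sigma^nA_*$ of the homology, whose bottom class corresponds to $1\otimes\Theta z$.

By Margolis's theorem \cite{ma}, a free $A$-summand in the cohomology of a bounded below spectrum of finite type is realized by an Eilenberg--MacLane wedge summand. So this bottom class comes from an element of order $2$ in $\pi_n(MSpin\wedge\Th(V))$. Its image in $\Omega_n^{Spin}$ is a torsion class represented by a core bundle $E^n\to Y^k$, and $\hur(E)=\Theta x$. Here
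\[
n=\sum n_i-6,\qquad k=\sum\beta_{n_i}-6.
\]
Lemma \ref{generators} gives
\[
5k-6-n=\sum(5\beta_{n_i}-n_i)-30\leq3(2+6+2)-30=0.
\]
Therefore $[E]\in\cC$ by Proposition \ref{small}, and the claim follows.

\emph{The bottom groups.} Let $n=4i-2$ with $i$ odd. The quotient $\Omega_n^{Spin}/(\eta\,\Omega_{n-1}^{Spin}+\mathcal E_n)$ is a $\Z_2$-vector space. Its dimension is the number of partitions $J$ of $i$ without ones. Define
\[
\Psi\colon\Omega_n^{Spin}\to\Z_2[b_1,b_2,\dots],\qquad\Psi(M)=\sum_{|J|=i}\sigma_J(M)b^J.
\]
This map vanishes on $\mathcal E_n$, since $H\Z_2$ is $KO$-acyclic. It vanishes on $\eta\,\Omega_{n-1}^{Spin}=\eta^2\,\Omega_{4i-4}^{Spin}$ for reasons of weight. The numbers $\sigma_J$ with $|J|>i$ vanish in dimension $4i-2$ \cite{abp}. Hence, for $N$ of dimension $0$ mod $8$, $\Psi(M\x N)$ is the product of $\Psi(M)$ and the part of $\Phi(N)$ of weight $\frac14\dim N$.

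Let $j\geq3$ be odd, and write $TM_j$ stably as a sum of complex line bundles $L$. The class $s_j$ in the $KO$-Pontrjagin classes is the realification of
\[
\sum_L(L-1)(L+\bar L-2)^{j-1}.
\]
The twisted $\hat A$-number of this complex class is $s_{2j-1}(c)[M_j]$, which is odd. Realification $K_{4j-2}\to KO_{4j-2}$ is reduction mod $2$. So $\Psi(M_j)$ has the leading term $b_j$.

Given a partition $J$ of $i$ without ones, choose an odd part $j$. Multiply $M_j$ by an element of $\cS$ representing the product of the $X_{j'}$ over the other parts $j'$, which exists by Lemma \ref{mono}. The value of $\Psi$ on this product has the same leading term as $\Phi(\prod_{j'\in J}X_{j'})$. These leading terms are distinct for distinct $J$. So our elements of $\cS$ form a basis of the quotient, which completes the induction.
\end{proof}

\section{The oriented case}\label{oriented}

We prove Theorem \ref{mt}\,(1). The groups $\Omega_2^{SO}$ and $\Omega_3^{SO}$ vanish. By (C1) and Proposition \ref{bundle}, it suffices to represent a set of ring generators of $\Omega_*^{SO}$ by cores. Modulo torsion this is Reiser's result: the $\CP^2$-bundles over products of complex projective spaces in \cite[Sec.~8]{fu} generate, and they are cores by (C3).

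For the torsion we recall Wall's theorem \cite{wa}. Let $\mathcal W_*$ be the ring of unoriented classes containing a manifold whose $w_1$ is induced by a map to $S^1$. It is polynomial on the classes $\CP^{2^i}$, $i\geq1$, and one class in each dimension $n\neq2^i,2^i-1$. For the latter one may take any element with $s_n(w)\neq0$. Taking a regular fiber of the map to $S^1$ defines an $\Omega_*^{SO}$-linear map $\partial\colon\mathcal W_n\to\Omega_{n-1}^{SO}$. Its image is the whole torsion subgroup. Its kernel consists of the orientable classes and contains all squares.

Write an even number which is not a power of $2$ as $n=\beta(2s+1)$, where $\beta$ is a power of $2$. Put $m=\beta-1$ and $l=s\beta$. The Dold manifold $D=S^m\x_{\Z_2}\CP^l$ is orientable and has $s_{n-1}(w)\neq0$ \cite{do}. Let $Q_n$ be the mapping torus of the involution of $D$ given by a reflection of $S^m$ and by $\operatorname{diag}(-1,1,\dots,1)$ on $\CP^l$. This differs from Wall's generator only in the second map, which simplifies the tangent bundle.

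The involution reverses orientation, so $Q_n\in\mathcal W_n$. Since $s_n=Sq^1s_{n-1}=w_1s_{n-1}$ on $Q_n$, it is a generator. Consequently the square-free products of the $Q_n$ generate $\mathcal W_*$ over $\Omega_*^{SO}$. So the torsion ideal is generated by the manifolds
\[
E=\partial(Q_{n_1}\x\dots\x Q_{n_r}),\qquad n_1<\dots<n_r.
\]
The class $\partial Q_6$ contains the Wu manifold, which is a core. We apply Corollary \ref{stable} to all the others.

Let $t$ be the M\"obius bundle over $S^1$. Then $Q_n$ is a core bundle with fiber $\CP^l$ over the real projective bundle $Y_n=P(t\oplus\R^m)$, which has dimension $\beta$. Let $L$ be the tautological line bundle. Stably $TY_n=L\otimes(t+m)$ and $V=(1+L)\otimes(t+l-1)$, hence
\[
TY_n\oplus V=(m+l-1)L+2L\otimes t+t.
\]
Now $m+l-1$ is even and $t\otimes\C$ is trivial. So this is the sum of $t$ and a multiple of $L\otimes\C$, and $L\otimes\C$ is induced from $\CP^{\beta/2}$.

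The manifold $E$ is a core bundle over the preimage $Y\subset\prod Y_{n_i}$ of the subtorus $\{\theta_1+\dots+\theta_r=0\}\subset(S^1)^r$. We have $\dim E=\sum n_i-1$ and $k=\dim Y=\sum\beta_i-1$, where $\beta_i$ belongs to $n_i$. On the subtorus $t_1\cdots t_r=1$, so in real $K$-theory
\[
\sum_{i=1}^r(t_i-1)=-\sum_{j=2}^r(t_1\cdots t_{j-1}-1)(t_j-1).
\]
Each summand on the right is induced from $S^1\wedge S^1=S^2$, and the last one is $(t_r-1)^2=0$. Therefore $TE|_Y$ is stably induced from a bundle $\zeta$ over
\[
Z_1=\prod_{i=1}^r\CP^{\beta_i/2}\x(S^2)^{\max(r-2,0)}.
\]

We have $n_i-2\beta_i\geq4$ unless $n_i=6$, in which case it is $2$. Since $E\neq\partial Q_6$, it follows that
\[
\dim E-2\geq2\dim Z_1\geq2k+2.
\]
So the stable class $\zeta-TZ_1$ is represented by a bundle $\xi$ of rank $\dim E-2-\dim Z_1$. The sphere bundle $Z=S(\xi\oplus\R)$ has dimension $\dim E-2$ and is a core by (C3). The map $Y\to Z_1\subset Z$ is homotopic to an embedding. This embedding has codimension $\geq3$, and $TZ|_Y$ is stably isomorphic to $TE|_Y$. By Corollary \ref{stable}, $E$ is cobordant to a core. This completes the proof of Theorem \ref{mt}.\qed

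\end{document}
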